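\documentclass[11pt]{article}
\usepackage{amsfonts,amsthm,amsmath,hyperref}

\DeclareMathOperator{\Gr}{Gr}
\newcommand{\R}{\mathbf{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bD}{\mathbf{D}}
\newenvironment{pf}[1][Proof]{\par\smallskip\noindent\textbf{#1:}~}{\qed\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\title{\textbf{The totally geodesic spectrum of a negatively curved manifold}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian $n$--manifold of negative sectional curvature. It always has infinitely many closed geodesics, whereas for a generic metric it has no totally geodesic submanifold of dimension between $2$ and $n-1$ \cite{MW}. McReynolds and Reid \cite{MR} proposed treating the totally geodesic surfaces of a Riemannian manifold as a spectrum. They asked how much of the geometry this spectrum controls, and whether a hyperbolic $3$--manifold with infinitely many such surfaces must be arithmetic. The last question was answered by Margulis--Mohammadi \cite{MM} and by Bader--Fisher--Miller--Stover \cite{BFMS1}, and the case of locally symmetric $M$ is now understood (\cite{BFMS1}, \cite{BFMS2}, \cite{BU}). This article concerns variable curvature, where the basic problems are these.

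\begin{question}\label{q1}
If $M$ has infinitely many maximal closed totally geodesic submanifolds of dimension at least $2$, must $M$ be locally symmetric?
\end{question}

\begin{question}\label{q2}
If a totally geodesic submanifold of dimension at least $2$ is not closed, must its closure be a locally symmetric totally geodesic submanifold?
\end{question}

Filip, Fisher and Lowe \cite[\S4.2]{FFL} conjectured positive answers, the second for maximal submanifolds. For real-analytic metrics they settled Question \ref{q1} for hypersurfaces, and Question \ref{q2} for hypersurfaces when $n$ is neither a multiple of $4$ nor $134$. We know of no earlier result on either question in higher codimension and variable negative curvature; see \cite{Han} for a related theorem about $M\times M$.

We fix our terms before stating the results. Write $M=\wt M/\Gamma$. A \emph{totally geodesic submanifold} of $M$ is an immersed manifold $L/\Gamma_L$, where $L\subset\wt M$ is complete, connected and totally geodesic and $\Gamma_L$ is its stabilizer. It is \emph{closed} if it is compact. It is \emph{maximal} if it is not $M$ and lies in no closed totally geodesic submanifold of larger dimension other than $M$. Set
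\[ k_0(n)=3\quad(n\le 7),\qquad k_0(n)=5\quad(8\le n\le 15),\qquad k_0(n)=9\quad(n\ge 16). \]
Our first two results prove both conjectures for analytic metrics and submanifolds of dimension at least $9$, with no restriction on the codimension.

\begin{theorem}\label{main1}
Let $M$ be a closed real-analytic $n$--manifold of negative curvature. If $M$ contains infinitely many maximal closed totally geodesic submanifolds of dimension at least $k_0(n)$, then $M$ is an arithmetic locally symmetric manifold of rank one.
\end{theorem}

\begin{theorem}\label{main2}
Let $M$ be as above. If a totally geodesic submanifold of dimension at least $k_0(n)$ is not closed, then its closure is a closed, locally symmetric, totally geodesic submanifold.
\end{theorem}

For $n\ge4$ these include the case of hypersurfaces, and Theorem \ref{main2} removes the restrictions on $n$ in \cite{FFL}. Both follow from a description of the whole $k$--dimensional spectrum, in which the only dimensions left out are those of the Hopf fibrations.

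\begin{theorem}\label{main3}
Let $M$ be as above and let $k\ge3$. If $k=4$ or $k=8$, assume that $n<2k$. Then, apart from finitely many closed ones, every $k$--dimensional totally geodesic submanifold of $M$ is locally symmetric and lies in a locally symmetric totally geodesic submanifold of larger dimension.
\end{theorem}

We do not treat metrics that are merely smooth, and we do not answer Questions \ref{q1} and \ref{q2} in dimensions below $k_0(n)$; see Section \ref{Final}.

The proof starts from an observation of \cite{FFL}: in an analytic metric, infinitely many totally geodesic submanifolds force a continuous family of them. The argument then divides according to whether a geodesic lies in a continuum of members of the family. If it does, we produce Killing fields on the members and then a larger symmetric submanifold. If it does not, we produce a homotopy sphere fibered by $(k-1)$--spheres, and Adams' theorem restricts $k$. Both halves rest on the following dynamical result, where $E^s$ and $E^u$ are the stable and unstable bundles of the unit tangent bundle $UM$.

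\begin{theorem}\label{main4}
Let $M$ be as above, and let $W\subset UM$ be a subanalytic submanifold, not necessarily compact, that is invariant under the geodesic flow. Then $\dim W=2\ell+1$ is odd, and $TW\cap E^s$ and $TW\cap E^u$ have dimension $\ell$ at every point. The orbits that have limit points in $W$ in both time directions are dense in $W$.
\end{theorem}

For compact $C^1$ submanifolds, results of this kind are due to Zeghib \cite{Ze}, and the idea of following unstable discs of maximal dimension out to spheres at infinity comes from that work. The new difficulty is that orbits may escape to the singularities of $\overline W$. The Killing fields of Section \ref{Symmetry} are the curvature of a totally geodesic foliation, as in \cite{CG}, and the bracket argument there is in the spirit of hyperbolic rank rigidity (\cite{Ham}, \cite{CNS}).

\section{Preliminaries}

This section gathers the background and notation used later.\smallskip

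\noindent\textbf{Notation:}~From now on $M$ is closed, connected, real-analytic and negatively curved. The geodesic flow is $\phi_t$, its generator is $X$, and \emph{invariant} means invariant under $\phi_t$. A tangent vector to $UM$ at $v$ is identified with a Jacobi field along the geodesic $\gamma_v$, so that $D\phi_t$ shifts time. The sphere at infinity of $\wt M$ is $S_\infty$, and $\partial_\pm$ are the endpoint maps. When these maps are used, it is understood that we have lifted to $\wt M$. Limit points of orbits are always taken over $M$.

\subsection{}

We use the following properties of subanalytic subsets of compact analytic manifolds (see \cite{BM} and \cite{DM}).
\begin{itemize}
\item[(S1)] Sets defined from subanalytic sets and analytic maps by first-order formulas are subanalytic. A subanalytic set $A$ is a finite union of connected analytic submanifolds, it has finite Hausdorff measure in its dimension, and $\dim(\overline A\setminus A)<\dim A$.
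\item[(S2)] The set $A^\circ$ of points near which $A$ is an analytic submanifold of dimension $\dim A$ is subanalytic, and $\dim(A\setminus A^\circ)<\dim A$. Likewise, a subanalytic map on a manifold is analytic on a dense open subanalytic set.
\item[(S3)] Let $A$ and $B$ be disjoint subanalytic submanifolds. Whitney's conditions hold at all $b$ outside a closed, nowhere dense, subanalytic subset of $B$. They imply that if $a_i\in A$, $a_i\to b$ and $T_{a_i}A\to T$, then $T$ contains $T_bB$ and every limit of the directions joining $a_i$ to its nearest point of $B$ in a chart.
\end{itemize}
The sets in (S2) and (S3) can be chosen canonically, so they are preserved by any analytic diffeomorphism that preserves the data. By a submanifold of $UM$ or of a similar bundle we mean an embedded one of pure dimension.

\subsection{}

Fix $k\ge2$. Let $\Gr$ be the bundle of $k$--planes tangent to $M$, let
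\[ Z=\{(P,v)~:~P\in\Gr,\ v\in P,\ |v|=1\}, \]
and let $\pi\colon Z\to UM$ be the projection. Parallel transport lifts $\phi_t$ to $Z$, and the lift is isometric on the fibers of $\pi$. Thus there is a continuous invariant splitting
\[ TZ=\R X\oplus E^s\oplus E^c\oplus E^u,\qquad E^c=\ker d\pi . \]
The stable and unstable leaves in $Z$ are smooth, vary continuously, and project diffeomorphically onto those in $UM$ (see \cite{BP}). On either space write $F=\R X\oplus E^s$. A curve tangent to $F$ stays in one weak stable leaf, and a curve tangent to $E^u$ stays in one unstable leaf. The map $\partial_+$ sends an unstable leaf homeomorphically onto the complement in $S_\infty$ of its backward endpoint.

\subsection{}

Let $\cT_k\subset\Gr$ be the set of planes $P$ for which $\exp(P)\subset\wt M$ is totally geodesic. By analyticity it is enough to test this on the unit ball of $P$, so $\cT_k$ is compact and subanalytic. A subset of $\cT_k$ is \emph{saturated} if, with each $P$, it contains all tangent planes of $\exp(P)$. A \emph{family} is a saturated, connected, subanalytic, analytic submanifold $Y\subset\cT_k$. Its \emph{members} are the submanifolds $\exp(P)\subset\wt M$ with $P\in Y$.

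\begin{lemma}\label{families}
Every saturated subanalytic set is a finite union of families. A family of dimension $k$ is a single closed totally geodesic submanifold. Any two members of a family are isometric.
\end{lemma}

\begin{pf}
Lifting each $P$ horizontally gives an analytic $k$--plane field on $\Gr$, whose integral manifolds are the tangent lifts of totally geodesic submanifolds. The local flows of analytic vector fields tangent to it preserve every saturated set, and they can move a point anywhere along its integral manifold. So if $A$ is saturated, then so are $\overline A$, $A^\circ$ and the components of $A^\circ$. The first claim follows by induction on dimension.

A family of dimension $k$ is one submanifold $L/\Gamma_L$. It has finite volume by (S1) and injectivity radius bounded below, so it is compact. Finally, a normal variation through totally geodesic submanifolds does not change the induced metric. Nearby members are therefore locally isometric. Being complete, simply connected and analytic, they are isometric.
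\end{pf}

Let $L$ be a member of a family $Y$. A curve $P_s$ in $Y$ through a tangent plane of $L$ gives a variation $\exp(P_s)$ of $L$. Let $V$ be the space of normal parts of the resulting variation fields. For every $x\in L$, the map $f\mapsto(f(x),\nabla f(x))$ identifies $V$ with the tangent space of $Y$ at $T_xL$, modulo the directions along $L$.

Each $f\in V$ restricts to a Jacobi field on every geodesic of $L$. Polarizing the Jacobi equation and using the Ricci identity, we obtain
\begin{equation}\label{hess}
\nabla^2_{a,b}f=H(a,b)f\qquad(a,b\in TL),
\end{equation}
where $H$ is a bounded tensor built from the curvature of $M$. Put $\|f\|_x=|f(x)|+|\nabla f(x)|$. By (\ref{hess}), these norms are uniformly comparable at points a bounded distance apart.

\section{Invariant sets: Theorem \ref{main4}}

Call a smooth submanifold of $UM$ \emph{transverse} if its tangent spaces meet $F$ only in $0$. For $A\subset UM$, let $r(A)$ be the largest dimension of a transverse submanifold contained in $A$. The heart of Theorem \ref{main4} is the following inequality.

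\begin{proposition}\label{rank}
If $A\subset UM$ is nonempty, compact, invariant and subanalytic, then $2r(A)+1\le\dim A$.
\end{proposition}

We need two tools. The first limits the set of rays that escape to a singular locus, and the second is a continuation principle at infinity.

\subsection{Escaping rays}

Let $\mathcal R(A)\subset S_\infty$ be the set of points $\xi$ such that the geodesic rays to $\xi$, projected to $UM$, converge to $A$. We use the following theorem of Liokumovich--Lishak--Nabutovsky--Rotman \cite{LLNR}; see also \cite{Pap}. \emph{For each $j\ge0$ there is an $\epsilon_j>0$ with this property. If every unit ball of a compact metric space has $(j+1)$--dimensional Hausdorff content less than $\epsilon_j$, then the space maps continuously to a $j$--dimensional simplicial complex with fibers of diameter at most $1$.}

\begin{lemma}\label{escape}
If $A$ is compact, invariant and subanalytic and $r(A)\le j$, then $\mathcal R(A)$ has topological dimension at most $j$.
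\end{lemma}

\begin{pf}
Write $A$ as a finite union of submanifolds. Their tangent spaces meet $E^u$ in dimension at most $j$, so the intersection of each with an unstable leaf lies locally in a $j$--dimensional submanifold. Hence the part of $A$ in a closed ball of an unstable leaf is a compact set of zero $(j+1)$--dimensional content. Such balls vary continuously in the $C^1$ topology, and $UM$ is compact. So $A$ has a closed neighborhood $N$ that meets every unit ball of every unstable leaf in a set of content less than $2^{-j-1}\epsilon_j$.

Let $K$ be a compact subset of an unstable leaf in $U\wt M$ such that $\phi_tK$ projects into $N$ for all $t\ge T$. Apply the quoted theorem to $\phi_tK$, with the distance of its leaf, and pull back by $\phi_t$. This gives maps from $K$ to $j$--dimensional complexes with arbitrarily small fibers, so $\dim K\le j$. The set $\mathcal R(A)$ is covered by countably many of the compact sets $\partial_+K$, and the sum theorem of dimension theory finishes the proof.
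\end{pf}

Recall from \cite[Chapter IV]{HW} that in a connected $\ell$--manifold, a set of dimension at most $\ell-1$ has dense complement, and a set of dimension at most $\ell-2$ does not separate.

\subsection{Parallel leaves}

Let $\Omega$ be an invariant submanifold of $UM$ or of $Z$. We say that $\Omega$ has \emph{rank $\ell$} if, at every point, $T\Omega\subset F\oplus E^u$ and $T\Omega\cap F$ has codimension $\ell$ in $T\Omega$. The first condition is automatic in $UM$.

\begin{lemma}\label{box}
Suppose that $\Omega$ has rank $\ell$. Every $w\in\Omega$ has a neighborhood $B\subset\Omega$ with the following properties.
\begin{itemize}
\item[(i)] $\partial_+B$ lies in a topological $\ell$--disc $\bD$, and points of $B$ with the same image lie in the same weak stable leaf.
\item[(ii)] Let $\Delta_i\subset\Omega$ be $\ell$--dimensional intrinsic balls of a fixed radius, with centers tending to $w$, whose angle with $E^u$ tends uniformly to $0$. Then there is a closed disc $\bD'\subset\bD$, with $\partial_+w$ in its interior, such that $\bD'\subset\partial_+(\Delta_i\cap B)$ for all large $i$.
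\end{itemize}
\end{lemma}

\begin{pf}
Choose a smooth map $q$ from a neighborhood of $w$ in $\Omega$ to $\R^{\dim\Omega-\ell}$, with $q(w)=0$, whose derivative is an isomorphism on the continuous bundle $T\Omega\cap F$. Then $\Delta_0=q^{-1}(0)$ projects to a transverse submanifold of $UM$, so $\partial_+$ is injective on it near $w$. For $y$ near $w$, Peano's theorem lifts the segment from $q(y)$ to $0$ to a curve tangent to $T\Omega\cap F$. This curve joins $y$ to $\Delta_0$ within a weak stable leaf. So (i) holds with $\bD=\partial_+\Delta_0$.

In (ii), the space $T_w\Omega\cap E^u$ has dimension at most $\ell$. Near $w$, the tangent planes of $\Delta_i$ are therefore close to this single space, and $\Delta_i$ contains a graph over it of fixed size and small slope. The map $\partial_+$ embeds this graph in $\bD$ and keeps its boundary a definite distance from the image of its center. Now apply invariance of domain.
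\end{pf}

A \emph{complete leaf} of $\Omega$ is a subset $S$ of the lift of $\Omega$ that is a closed submanifold of an unstable leaf and is homeomorphic to $\R^\ell$. If $\eta$ is its backward endpoint, then
\[ \Lambda(S)=\partial_+S\cup\{\eta\} \]
is a topological $\ell$--sphere. For $\xi\in\partial_+S$, let $S(\xi)$ be the point of $S$ with forward endpoint $\xi$. Two complete leaves $S$ and $S'$ are \emph{parallel at $\xi$} if $S(\xi)$ and $S'(\xi)$ exist and lie in the same weak stable leaf.

\begin{lemma}\label{parallel}
Let $\Omega$ have rank $\ell\ge2$, and let $S,S'$ be complete leaves with backward endpoints $\eta,\eta'$. Suppose that the set of $\xi$ for which the orbit of $S(\xi)$ has no forward limit point in $\Omega$ has dimension at most $\ell-2$. If $S$ and $S'$ are parallel on a nonempty open subset of $\Lambda(S)$, then $\Lambda(S)=\Lambda(S')$, and they are parallel at every point of this sphere other than $\eta$ and $\eta'$.
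\end{lemma}

\begin{pf}
The set $J$ where they are parallel is closed in the connected manifold $\Lambda(S)\setminus\{\eta,\eta'\}$, by continuity of the stable foliation. Suppose that $\xi\in J$ and that the orbit of $S(\xi)$ has a forward limit point $w\in\Omega$. The orbits of $S(\xi)$ and $S'(\xi)$ are asymptotic, so both enter the same lift of the neighborhood $B$ of $w$. By invariance of domain, the two leaves there map onto neighborhoods of $\xi$ in $\bD$. By Lemma \ref{box}(i), $\xi$ is an interior point of $J$.

The frontier of $J$ thus has dimension at most $\ell-2$ and cannot separate. Since $J$ has nonempty interior, it is everything. Hence $\Lambda(S)\subset\Lambda(S')$, and these spheres of equal dimension coincide.
\end{pf}

\subsection{Proof of Proposition \ref{rank}}

Let $A$ be a counterexample of least dimension $d$, and put $\ell=r(A)$, so that $2\ell\ge d$. The set $\Sigma=A\setminus A^\circ$ is compact and invariant, of dimension at most $d-1$. By minimality, $r(\Sigma)\le\ell-1$. Hence $A^\circ$ contains a transverse $\ell$--manifold. The set $\Omega\subset A^\circ$ on which $TA\cap F$ has the largest possible codimension $\ell$ is therefore nonempty. It is open, invariant, and of rank $\ell$. Since $D\phi_t$ pushes any subspace meeting $F$ trivially towards $E^u$,
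\begin{equation}\label{limit}
\text{a forward limit point in $A^\circ$ of an orbit of $\Omega$ lies in $\Omega$.}
\end{equation}

\noindent\emph{Step 1: $\Omega$ has a complete leaf.} Let $\Delta\subset\Omega$ be a small transverse $\ell$--disc. By Lemma \ref{escape}, the orbit of some interior point $v\in\Delta$ does not converge to $\Sigma$. By (\ref{limit}), there are $t_i\to\infty$ and $g_i\in\Gamma$ with $v_i=g_i^{-1}\phi_{t_i}v\to w\in\Omega$. Apply Lemma \ref{box}(ii) to balls about $v_i$ in $g_i^{-1}\phi_{t_i}\Delta$, and let $\bD'$ be the resulting disc. As $j\to\infty$, the set $g_j\bD'$ is the image under $\partial_+$ of a subset of $\Delta$ that shrinks to $v$.

Fix a large $i$. The map $g_i^{-1}\partial_+$ sends a neighborhood of $v$ in $\Delta$ into $\bD'$. So for $j$ much larger than $i$, the element $g=g_i^{-1}g_j$ satisfies $g\bD'\subset\bD'$. Its attracting fixed point then lies in $\bD'$, and so it is the forward endpoint of a vector of $A$. Since $A$ is closed, it contains the closed orbit determined by $g$. By the Anosov closing lemma this orbit passes arbitrarily near $w$ when $i$ is large, so it lies in $\Omega$. It is a hyperbolic closed orbit of the flow on $\Omega$ with $\ell$ unstable directions. The unstable manifold in $\Omega$ of one of its points is a complete leaf $S$. Write $\Lambda=\Lambda(S)$, and let $\eta$ be the backward endpoint.

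If $d=\ell+1$, the flow expands the $d$--dimensional volume of the invariant subset of $A$ swept out by $S$. This is impossible, since that volume is finite and positive. So $2\ell\ge d\ge\ell+2$, and $\ell\ge2$.\smallskip

\noindent\emph{Step 2: $S$ satisfies the hypothesis of Lemma \ref{parallel}.} Let $\Sigma_1$ be the set of points near which $\Sigma$ is an analytic $(d-1)$--manifold along which $A^\circ$ satisfies Whitney's conditions. Then $\Sigma_2=\Sigma\setminus\Sigma_1$ is compact, invariant and subanalytic, of dimension at most $d-2$. By minimality, $r(\Sigma_2)\le\ell-2$. In view of (\ref{limit}) and Lemma \ref{escape}, it suffices to show that the leaves $\phi_tS$ do not accumulate at any point $b\in\Sigma_1$.

Choose a chart at $b$ in which $\Sigma$ is linear, and let $\rho$ be the Euclidean distance to $\Sigma$. Let $a_i\to b$ be points on complete leaves $S_i$. Pass to a subsequence along which $T_{a_i}A\to T$, $T_{a_i}S_i\to U$ and $\nabla\rho(a_i)\to\mathbf n$. By (S3) and a dimension count, $T=T_b\Sigma\oplus\R\mathbf n$. The space $U\subset T\cap E^u$ has dimension $\ell>r(\Sigma)$, so it is not contained in $T_b\Sigma$. Thus $\mathbf n$ is not orthogonal to $U$.

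It follows that, near $b$, the gradient of $\rho$ along any complete leaf has length bounded below. A descending gradient curve that starts close enough to $b$ then stays near $b$ and reaches $\rho=0$ after finite length. Its endpoint lies in the leaf, by completeness, and in $\Sigma$. This is a contradiction.\smallskip

\noindent\emph{Step 3: all geodesics with endpoints in $\Lambda$ lie in $A$.} By Step 2, for a dense set of $\xi\in\Lambda$ there are $t_i\to\infty$ and $g_i\in\Gamma$ such that $g_i^{-1}\phi_{t_i}S(\xi)$ converges to a point of $\Omega$. By Lemma \ref{box}, the complete leaves $g_i^{-1}\phi_{t_i}S$ are pairwise parallel on an open set once $i$ is large. Lemma \ref{parallel} gives $g_i^{-1}\Lambda=g_j^{-1}\Lambda$ for large $i,j$. So the elements $g_jg_i^{-1}$ stabilize $\Lambda$, and as $j\to\infty$ they move a base point to $\xi$.

The stabilizer of $\Lambda$ therefore has limit set $\Lambda$, and the orbit of $\eta$ under it is dense in $\Lambda$. Every geodesic from a point of this orbit to another point of $\Lambda$ lies in $A$. As $A$ is closed, it contains all geodesics with both endpoints in $\Lambda$. Hence $d\ge2\ell+1$, contrary to our choice of $A$.\qed

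\subsection{Proof of Theorem \ref{main4}}

Let $d=\dim W$. Proposition \ref{rank}, applied to $\overline W$, shows that $TW\cap F$ has codimension at most $(d-1)/2$ in $TW$. Thus $\dim(TW\cap E^s)\ge(d-1)/2$. The flip $v\mapsto-v$ gives the same bound for $E^u$, and both bounds must be equalities. So $d=2\ell+1$, and both $W$ and its flip have rank $\ell$.

By Lemma \ref{box} and invariance of domain, the endpoint maps and the time parameter identify a small open set of $W$ with an open subset of $\bD^-\times\bD^+\times\R$, where $\bD^\pm$ are $\ell$--discs. The frontier $A=\overline W\setminus W$ is compact and invariant, of dimension less than $d$. Hence $A$ and its flip $-A$ have $r\le\ell-1$. By Lemma \ref{escape}, the pairs of endpoints that avoid $\mathcal R(-A)$ and $\mathcal R(A)$ respectively are dense in $\bD^-\times\bD^+$. They give the required orbits.\qed

\subsection{Splitting a family}

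We next lift Theorem \ref{main4} to $Z$.

\begin{proposition}\label{split}
Let $Y$ be a family and let $\Omega$ be its preimage in $Z$. Then $T\Omega$ is the direct sum of its intersections with $\R X$, $E^s$, $E^c$ and $E^u$. These have constant dimensions $1,\ell,c,\ell$.
\end{proposition}

\begin{pf}
A limit of split subspaces is split, and the four dimensions are upper semicontinuous. As $\Omega$ is connected, it suffices to find a dense set of points at which $T\Omega$ splits with equal stable and unstable dimensions.

Let $W=\pi(\Omega)^\circ$, and let $\Omega_0$ be the set of points of $\Omega$ over $W$ at which $\pi|_\Omega$ has maximal rank. Then $\Omega_0$ is invariant, open and dense in $\Omega$, and $\pi\colon\Omega_0\to W$ is a submersion. Put $\Sigma=\overline\Omega\setminus\Omega_0$. The compact fibers $\Sigma\cap\pi^{-1}(v)$ vary upper semicontinuously with $v\in W$. By Baire's theorem they vary continuously at a dense set of points. That set is subanalytic, so its interior $W'$ is dense in $W$; it is also invariant.

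By Theorem \ref{main4}, for a dense set of $y\in\Omega_0$ the orbit of $\pi(y)$ has limit points in $W'$ in both directions. The distance within the fiber from $\phi_ty$ to $\Sigma$ is a positive constant. Hence the orbit of $y$ has limit points in $\Omega_0$ in both directions.

Let $J\in TW\cap E^s$ be a vector at $\pi(y)$. Lift it to $\zeta=\zeta^s+\zeta^c\in T_y\Omega$, with $\zeta^s\in E^s$ and with $\zeta^c\in E^c$ orthogonal to $T\Omega\cap E^c$. The flow contracts $\zeta^s$ and is isometric on $E^c$, and $T\Omega\cap E^c$ is a continuous bundle on $\Omega_0$. At a forward limit point in $\Omega_0$ we obtain a vector of length $|\zeta^c|$ that both lies in $T\Omega\cap E^c$ and is orthogonal to it. So $\zeta^c=0$. The same argument applies to $E^u$, and the splitting of $TW$ lifts to $T_y\Omega$.
\end{pf}

Write $\ell=k-1+m$, so that $\dim Y=k+2m+c$. Let $L$ be a member of $Y$ and let $v\in UL$. Dividing $T\Omega$ by the directions along $UL$ gives
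\begin{equation}\label{Vsplit}
V=V^+(v)\oplus V^0(v)\oplus V^-(v),
\end{equation}
with summands of dimensions $m,c,m$ that depend continuously on $v$. Here $V^0(v)$ consists of the fields that vanish along $\gamma_v$; by (\ref{hess}), their norm $\|f\|$ is constant along $\gamma_v$. The space $V^\pm(v)$ consists of the fields with $\|f\|_{\gamma_v(t)}\to0$ as $t\to\pm\infty$. The next two sections treat the cases $c>0$ and $c=0$.

\section{Symmetry from intersections: the case $c>0$}\label{Symmetry}

\begin{proposition}\label{cpos}
Let $k\ge3$ and let $Y$ be a family with $c>0$. Then every member of $Y$ is a symmetric space, and lies in a totally geodesic symmetric subspace of $\wt M$ of larger dimension.
\end{proposition}

This follows from two lemmas, whose proofs we postpone.

\begin{lemma}\label{killing}
Under these hypotheses, every member of $Y$ is a symmetric space.
\end{lemma}

\begin{lemma}\label{brackets}
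Let $W\subset UM$ be an invariant subanalytic submanifold. For $v\in W$, let $\cE(v)$ be the space of vectors $w\perp v$ whose parallel extension $w(t)$ along $\gamma_v$ makes both $e^{t}w(t)$ and $e^{-t}w(t)$ Jacobi fields belonging to $T_vW$. For all $v$ in a dense open subset of $W$, there is a totally geodesic symmetric subspace $Q\subset\wt M$ tangent to $v$ and to $\cE(v)$.
\end{lemma}

\begin{pf}[Proof of Proposition \ref{cpos}]
By Lemmas \ref{families} and \ref{killing}, the members are isometric to one symmetric space of rank one. Rescale $M$ so that its largest curvature is $-1$. The map $\pi$ has constant rank on $\Omega$, with fibers of dimension $c$. For a dense set of $(P,v)\in\Omega$, the vector $v$ lies in $W=\pi(\Omega)^\circ$ and Lemma \ref{brackets} provides a subspace $Q$.

Let $L'$ be any member tangent to $v$, and let $P'$ be its tangent plane there. Since $UL'\subset\pi(\Omega)$, the $(-1)$--eigenspace of $R(\cdot,v)v$ in $P'$ lies in $\cE(v)$. In a rank one symmetric space, the remaining eigenspace in $v^\perp$ is spanned by the vectors $R(w,w')v$ with $w,w'$ in the $(-1)$--eigenspace. The tangent space of $Q$ is invariant under $R$, so it contains $P'$. There is more than one such $P'$ because $c>0$. Hence $\dim Q>k$.

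This proves the claim for a dense set of $P\in Y$. The planes tangent to totally geodesic symmetric subspaces of a given dimension form a compact set, so it holds for all $P$.
\end{pf}

\begin{pf}[Proof of Lemma \ref{killing}]
Let $L$ be a member. For $f,h\in V$, define a vector field $\kappa_{f,h}$ on $L$ by
\[ \langle\kappa_{f,h},a\rangle=\langle\nabla_af,h\rangle-\langle f,\nabla_ah\rangle . \]
When $a$ is the velocity of a geodesic, the right side is the Wronskian of two Jacobi fields and is constant. So $\kappa_{f,h}$ is a Killing field. By (\ref{hess}), $|\kappa_{f,h}|+|\nabla\kappa_{f,h}|\le C\|f\|\,\|h\|$ pointwise.

Let $x$ be in the dense open set where evaluation $f\mapsto f(x)$ has maximal rank. Take a unit vector $v$ at $x$ and a nonzero $f\in V^0(v)$. Then $f(x)=0$, so $\nabla_af\ne0$ for some $a\in T_xL$. Since the rank is constant near $x$, there is a smooth map $x'\mapsto f_{x'}\in V$ with $f_x=f$ and $f_{x'}(x')=0$. Differentiating in the direction $a$ gives an $h\in V$ with $h(x)=\nabla_af$. Then $\kappa_{f,h}(x)\ne0$. The $V^0(v)$--component of $h$ contributes nothing at $x$, so by (\ref{Vsplit}) we may take $h$ in $V^+(v)$ or in $V^-(v)$. Thus there is a nonzero Killing field $\kappa$ with $|\kappa|+|\nabla\kappa|\to0$ towards one endpoint $\xi$ of $\gamma_v$.

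Killing fields satisfy an equation of the form (\ref{hess}), so this decay holds along every ray to $\xi$, and the flow of $\kappa$ fixes $\xi$. If $\kappa$ had a zero, convexity of $|\kappa|$ would make it vanish on a ray to $\xi$. On that ray $|\nabla\kappa|$ would be constant, hence zero, which forces $\kappa=0$. If the flow fixed a second point at infinity, it would preserve a geodesic ending at $\xi$, on which $|\kappa|$ would be constant and hence zero. So the flow of $\kappa$ is parabolic with fixed point $\xi$.

Let $G$ be the identity component of the isometry group of $L$. We have shown that a dense set of geodesics have a parabolic fixed point of $G$ as an endpoint. These fixed points are therefore dense in $\partial L$. Each lies in the closure of every $G$--orbit, so $G$ acts minimally on $\partial L$.

Like every connected Lie group, $G$ has a closed cocompact solvable subgroup. This subgroup is not compact, because $G$ is not. By \cite{AB}, it preserves a point or a pair of points of $\partial L$. So $G$ has a compact orbit in $\partial L$, and is transitive there by minimality. As $\partial L\cong S^{k-1}$ is compact and simply connected, a maximal compact subgroup $K<G$ is also transitive on it \cite{Mo}. Now $K$ fixes some $x\in L$ and is transitive on the unit sphere at $x$. The orbit $Gx$ has positive dimension and a $K$--invariant tangent space, so $Gx=L$. Thus $L$ is two-point homogeneous, and hence symmetric \cite{Wo}.
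\end{pf}

\begin{pf}[Proof of Lemma \ref{brackets}]
The spaces $\cE(v)$ are invariant under parallel transport along the flow, and $R(w,v)v=-w$ on them. They depend subanalytically on $v$, since the Jacobi equation need only be tested for $0\le t\le1$. After replacing $W$ by a dense open invariant subanalytic subset, we may assume that $\cE$ is an analytic bundle on each component.

On a flow box choose a frame $w_a$ of $\cE$ that is parallel along the flow. Let $U_a^\pm$ be the vector field on $W$ given by the Jacobi field $e^{\pm t}w_a$. Let $\cD_1\subset TW$ be spanned by $X$ and the $U_a^\pm$. We have
\begin{equation}\label{eigen}
D\phi_t\,U_a^\pm=e^{\pm t}\,U_a^\pm\circ\phi_t .
\end{equation}

We first claim that
\begin{equation}\label{mixed}
[U_a^+,U_b^-]\in\cD_1 .
\end{equation}
Modulo $\cD_1$, this bracket is the value on $(w_a,w_b)$ of a continuous tensor $\tau\colon\cE\otimes\cE\to TW/\cD_1$. By (\ref{eigen}), $\tau$ is invariant under the flow. We may regard $\tau_v(w,w')$ as a Jacobi field orthogonal to $\dot\gamma_v$ and $\cE$. If the orbit of $v$ has limit points in $W$ in both directions, this field is bounded along sequences of times tending to $+\infty$ and to $-\infty$. It therefore vanishes, as the curvature is negative. Such $v$ are dense by Theorem \ref{main4}, which proves (\ref{mixed}).

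Let $\cD_j$ be spanned by the brackets of at most $j$ sections of $\cD_1$. We work on the dense open set where all the $\cD_j$ have locally constant rank. Consider a nested bracket of $j\ge2$ of the fields $X,U_a^\pm$. If it involves $X$ or both signs, then it lies in $\cD_{j-1}$; this follows by induction from (\ref{eigen}), (\ref{mixed}) and the Jacobi identity. So $\cD_j$ is spanned by $\cD_{j-1}$ and the fields
\[ U_I^\pm=[U^\pm_{a_1},[U^\pm_{a_2},\dots,[U^\pm_{a_{j-1}},U^\pm_{a_j}]\dots]],\qquad I=(a_1,\dots,a_j). \]

We claim that $\cD_j$ consists exactly of the Jacobi fields with values in $\R\dot\gamma_v\oplus\cE_j$. Here $\cE_j\subset v^\perp$ is a bundle spanned along each geodesic by parallel eigenfields of $R(\cdot,\dot\gamma_v)\dot\gamma_v$ with constant eigenvalues. This holds for $j=1$ with $\cE_1=\cE$; assume it for $j-1$.

Let $p\colon UM\to M$ be the projection, and let $z^\pm$ be the component of $dp(U_I^\pm)$ orthogonal to $\R v\oplus\cE_{j-1}$. By (\ref{eigen}) and the inductive hypothesis, $e^{\pm jt}z^\pm(\phi_tv)$ are Jacobi fields. The fields $U_a^+-U_a^-$ are killed by $dp$, and so are their brackets. Their nested bracket indexed by $I$ equals $U_I^++(-1)^jU_I^-$ modulo $\cD_{j-1}$. Hence $z^-=(-1)^{j+1}z^+$. Writing $z(t)=z^+(\phi_tv)$, we find that both $e^{jt}z$ and $e^{-jt}z$ are Jacobi fields:
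\[ z''\pm2jz'+j^2z+R(z,\dot\gamma_v)\dot\gamma_v=0 . \]
Thus $z'=0$ and $R(z,\dot\gamma_v)\dot\gamma_v=-j^2z$. Adjoining these fields $z$ to $\cE_{j-1}$ gives $\cE_j$ and proves the claim.

For large $j$ the distribution $\cD_j$ is integrable. Let $s$ be the rank of $\cE_j$. An integral manifold $\mathcal I$ has dimension $2s+1$, and $p$ has constant rank $s+1$ on it. Locally $Q_0=p(\mathcal I)$ is a submanifold with tangent space $\R v\oplus\cE_j(v)$ at $p(v)$. By dimensions, $\mathcal I$ is open in $UQ_0$.

Since $\mathcal I$ is tangent to $X$, the second fundamental form of $Q_0$ vanishes on an open set of unit vectors at each point. So $Q_0$ is totally geodesic. By the claim, $(\nabla_vR)(\cdot,v)v$ vanishes on $TQ_0$ for the same open set of $v$, and hence for all $v\in TQ_0$. This implies that $Q_0$ is locally symmetric. By analyticity it extends to the required complete subspace $Q$.
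\end{pf}

\section{Fibering a sphere: the case $c=0$}

\begin{proposition}\label{czero}
Let $k\ge3$ and let $Y$ be a family with $c=0$ and $\dim Y>k$. Then $k=4$ or $k=8$, and $n\ge2k$.
\end{proposition}

We begin with what can be learned along a single member.

\begin{lemma}\label{parity}
Let $k\ge3$ and let $Y$ be a family with $c=0$. Then $m$ is even. If $m>0$, then $k-1\le m\le n-k$.
\end{lemma}

\begin{pf}
Assume $m>0$ and let $L$ be a member. The norms $\|\cdot\|_x$ are comparable at bounded distance, so $V^+(v)$ depends only on $\xi=\partial_+v$. Call it $V(\xi)$. By (\ref{Vsplit}), $V=V(\xi)\oplus V(\eta)$ for all distinct $\xi,\eta\in\partial L$. A field in $V(\xi)$ is determined by its restriction to a geodesic ending at $\xi$. That restriction is a stable Jacobi field, so it is determined by its value at one point. Hence $m\le n-k$.

Fix $\xi_0\in\partial L$ and identify $\partial L\setminus\{\xi_0\}$ with $\R^{k-1}$. For $u\in\R^{k-1}$, the space $V(u)$ is the graph of a linear map $A(u)$ from a fixed complement of $V(\xi_0)$ to $V(\xi_0)$. The map $A$ is continuous, and $A(u)-A(u')$ is invertible when $u\ne u'$. Applying $A(u)$ to a fixed nonzero vector gives a continuous injection $\R^{k-1}\to\R^m$, so $m\ge k-1$. The function $\det(A(u)-A(-u))$ has no zero on the connected sphere $S^{k-2}$, and the antipodal map multiplies it by $(-1)^m$. So $m$ is even.
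\end{pf}

This parity makes the frontier of a family small enough for Lemma \ref{parallel} to apply.

\begin{lemma}\label{frontier}
Under the hypotheses of Proposition \ref{czero}, the set $A=\pi(\overline\Omega\setminus\Omega)$ is empty or satisfies $r(A)\le\ell-2$.
\end{lemma}

\begin{pf}
By Lemma \ref{families}, $\overline Y\setminus Y$ is a finite union of families, each of smaller dimension than $Y$. Let $Y_1$ be one of them, with preimage $\Omega_1\subset Z$ and invariants $m_1,c_1$. By (S3), at some point $T\Omega_1$ is contained in a limit of tangent spaces of $\Omega$, and so in $F\oplus E^u$. Hence $c_1=0$. Both $m_1$ and $m$ are even and $m_1<m$, so $\dim\Omega_1\le\dim\Omega-4=2\ell-3$. Now apply Proposition \ref{rank} to $A$.
\end{pf}

\begin{pf}[Proof of Proposition \ref{czero}]
By Proposition \ref{split}, $\Omega$ has rank $\ell=k-1+m\ge k$ in both time directions. As in the proof of Lemma \ref{box}, Peano's theorem applied to $T\Omega\cap E^u$ shows that $\Omega$ is foliated by $\ell$--dimensional submanifolds of unstable leaves. The plaques have locally uniform size.

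Suppose that the orbit of $y$ has a backward limit point in $\Omega$. Then the leaf through $y$ is an increasing union of forward images of plaques of definite size. It is therefore closed in its unstable leaf, and it is homeomorphic to $\R^\ell$ by \cite{Br}. So it is a complete leaf. An orbit in $\Omega$ with no forward limit point in $\Omega$ has its forward endpoint in $\mathcal R(A)$, and likewise in backward time, since $A=-A$. By Lemmas \ref{escape} and \ref{frontier}, $\mathcal R(A)$ has dimension at most $\ell-2$. Locally $\Omega$ is an open subset of $\bD^-\times\bD^+\times\R$, as in the proof of Theorem \ref{main4}. We conclude that the union of the complete leaves is dense, and that each of them satisfies the hypothesis of Lemma \ref{parallel}.

Let $C$ be a component of the lift of $\Omega$ to the bundle $\wt Z$ over $\wt M$. By Lemma \ref{box}, two complete leaves that pass close enough to a given point of $C$ are parallel on an open set. Since $C$ is connected, Lemma \ref{parallel} shows that all complete leaves in $C$ have the same sphere $\Lambda$ and are parallel to one another. In particular $\partial_+C$ is a dense subset of $\Lambda$. As $C$ is preserved by $(P,v)\mapsto(P,-v)$, we have $\partial_-C=\partial_+C$. So the backward endpoints of the complete leaves in $C$ are dense in $\Lambda$.

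Let $U\Lambda\subset U\wt M$ be the set of vectors with both endpoints in $\Lambda$. It is the product of $\R$ with the space of pairs of distinct points of $\Lambda$, so it is homotopy equivalent to $S^\ell$. Given $v\in U\Lambda$, choose a complete leaf $S\subset C$ whose backward endpoint is not $\partial_+v$. Let $\sigma(v)$ be the point over $v$ in the weak stable leaf of $S(\partial_+v)$. Since the leaves are parallel, $\sigma(v)$ does not depend on $S$. Thus $\sigma\colon U\Lambda\to\wt Z$ is a continuous section, with closed image. The complete leaves are dense both in this image and in $C$. Therefore
\[ \overline C=\sigma(U\Lambda)\simeq S^\ell . \]

On the other hand, $\overline C$ contains $(P,v')$ for every unit $v'\in P$ whenever it contains $(P,v)$. So it is the unit sphere bundle of the tautological $k$--plane bundle over a connected set $\mathcal B$ of planes. Use cohomology with coefficients in $\mathbf Z/2$. Since $\ell\ge k$, the Gysin sequence shows that $H^i(\mathcal B)=0$ for $0<i<k$, and that the Stiefel--Whitney class $w_k$ is nonzero. The Thom space thus has no cohomology in degrees strictly between $k$ and $2k$, and its Thom class $\theta$ has $\theta^2=w_k\theta\ne0$. By Adams' solution of the Hopf invariant one problem \cite{Ad}, this is possible only for $k=1,2,4,8$.

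Hence $k=4$ or $8$. By Lemma \ref{parity}, $m$ is even and at least $k-1$. So $m\ge k$ and $n\ge k+m\ge2k$.
\end{pf}

\section{Finiteness: Theorems \ref{main1}, \ref{main2} and \ref{main3}}

\begin{pf}[Proof of Theorem \ref{main3}]
By Lemma \ref{families}, $\cT_k$ is a finite union of families. Those of dimension $k$ give finitely many closed totally geodesic submanifolds, which we call \emph{exceptional}. Every other family has $c>0$ by Proposition \ref{czero}, and Proposition \ref{cpos} applies to its members.
\end{pf}

Theorem \ref{main3} applies to every $k$ with $k_0(n)\le k\le n$. Starting from a non-exceptional submanifold $N$ of dimension at least $k_0(n)$, apply it repeatedly. The dimension increases at each step, so we eventually reach an exceptional submanifold, possibly $M$ itself. Hence
\begin{equation}\label{closed}
\begin{gathered}
\text{$N$ lies in a closed, locally symmetric, totally geodesic}\\
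\text{submanifold $Q$ with $\dim Q>\dim N$.}
\end{gathered}
\end{equation}

\begin{pf}[Proof of Theorem \ref{main1}]
There are only finitely many exceptional submanifolds, so some maximal $N$ of dimension at least $k_0(n)$ is not exceptional. Maximality forces $Q=M$ in (\ref{closed}). Thus $M$ is locally symmetric, and it has rank one because its curvature is negative.

A finite volume real or complex hyperbolic manifold with infinitely many maximal totally geodesic submanifolds of dimension at least $2$ is arithmetic, by \cite{BFMS1} and \cite{BFMS2}. Quaternionic and Cayley hyperbolic lattices are always arithmetic, by \cite{Co} and \cite{GS}.
\end{pf}

\begin{pf}[Proof of Theorem \ref{main2}]
A submanifold $N$ that is not closed is not exceptional, so (\ref{closed}) applies. Payne \cite{Pay} deduced from Ratner's theorem that, in a finite volume locally symmetric manifold of noncompact type, the closure of an immersed totally geodesic locally symmetric manifold of noncompact type and the same rank is a totally geodesic submanifold. Apply this to $N$ in $Q$, both of which have rank one.
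\end{pf}

\section{Examples}

We illustrate the two cases of the proof, and then the theorems.

\subsection{}

Let $M$ be a compact quotient of $\mathbf H^r_{\mathbf K}$, where $r\ge2$ and $\mathbf K$ is the quaternions, or $r=2$ and $\mathbf K$ is the octonions. The $\mathbf K$--lines form a family with $k=4$ or $8$, $c=0$ and $m=k(r-1)$. Here $\Lambda=S_\infty$, and the bundle $\overline C\to\mathcal B$ is the Hopf fibration up to homotopy. For $r=2$ we have $n=2k$, so Proposition \ref{czero} is sharp.

\subsection{}

Let $M$ be a compact quotient of $\mathbf H^k_{\mathbf C}$, with curvature in $[-4,-1]$. The totally real $k$--dimensional subspaces form a family with $c>0$. In this case $\cE(v)=(\mathbf Cv)^\perp$. The remaining direction $iv$, of curvature $-4$, appears in $\cE_2$, and $Q=\wt M$. So the brackets in Lemma \ref{brackets} cannot be dispensed with.

\subsection{}

Suppose that $M$ is not homotopy equivalent to a locally symmetric manifold, as for the branched covers of Gromov--Thurston \cite{GT} and Stover--Toledo \cite{ST}. By (\ref{closed}), every analytic metric of negative curvature on $M$ has only finitely many maximal totally geodesic submanifolds of dimension at least $9$, and all of them are closed.

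\section{Final remarks and questions}\label{Final}

We end with what our argument leaves open.

\subsection{The Hopf dimensions}

Propositions \ref{split} and \ref{czero} show that a family with $c=0$ and $k\ge3$ has the topology of a Hopf fibration. They do not identify its geometry, and for $k=2$ our parity argument is not available.\smallskip

\noindent\textbf{Question.} \emph{For a family with $c=0$ and $\dim Y>k$, is the flow on $\overline\Omega$ modeled on the geodesic flow of a complex, quaternionic or Cayley hyperbolic manifold?}

\subsection{The dimensions $3$, $5$, $6$ and $7$}

For these $k$, Theorem \ref{main3} answers Question \ref{q1} for analytic metrics and every $n$, provided that maximality is taken among all totally geodesic submanifolds, closed or not. With the usual definition, the one remaining obstacle is that the chain leading to (\ref{closed}) might stop at a non-closed submanifold of dimension $4$ or $8$.

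\subsection{Smooth metrics}

Analyticity enters chiefly to turn infinitely many submanifolds into a family, and to control the singularities of that family.\smallskip

\noindent\textbf{Question.} \emph{Does Theorem \ref{main1} hold for smooth metrics in arbitrary codimension?}

\end{document}
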